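\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\bm{1}}
\newcommand{\z}{{\bar z}}
\newcommand{\h}{{\bar h}}
\newcommand{\p}{{\bar p}}
\newcommand{\uz}{\underline{z}}
\newcommand{\la}{\lambda}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Ld}{\overline{L}}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\title[Compact conformal manifolds]{Full vertex algebras and anisotropic lattices\\
-- compact conformal manifolds in 2d CFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The familiar continuous families of two dimensional conformal field theories run off to infinity, and the distance conjectures suggest that every family does. We show that this is not so. From any indefinite even lattice without isotropic vectors we construct a family of unitary full vertex operator algebras with equal left and right central charges and modular invariant partition functions. No member has a relevant field, every marginal field of every member is tangent to the family, and the isomorphism classes form a closed manifold. Circles, closed hyperbolic surfaces, closed hyperbolic three-manifolds and compact quotients of a product of two hyperbolic planes arise in this way.
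\end{abstract}

\maketitle

\section*{Introduction}

A conformal field theory need not be isolated. In two dimensions its scalar fields of scaling dimension two, the \emph{marginal fields}, are the possible directions of a deformation preserving conformal symmetry. The theories reached by such deformations form its \emph{conformal manifold}, and the two point function of marginal fields is a Riemannian metric on it \cite{Za}. The standard examples are the sigma models on tori \cite{Na} and on Calabi--Yau manifolds. They are not compact, because the target can be made arbitrarily large.

Kontsevich and Soibelman \cite{KS} proposed that a family can degenerate only by losing its spectral gap. Ooguri and Vafa \cite{OV} conjectured that a moduli space of positive dimension in quantum gravity has infinite diameter, and contains no non-contractible loop which is shortest in its homotopy class. Their distance conjectures were later carried over to conformal manifolds \cite{BC,PRVV}. In four dimensions compact conformal manifolds are known \cite{BN}. In two dimensions, Ooguri and Wang \cite{OW} bounded the rate at which the gap closes at infinite distance, and the classification at $c=1$ by Eberhardt and Levine \cite{EL} leaves only isolated points and one non-compact component. These results describe the ends of a conformal manifold, but do not say whether it must have one:
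\begin{quote}
\emph{Can a unitary two dimensional conformal field theory with discrete spectrum have a compact conformal manifold of positive dimension?}
\end{quote}

A rigorous answer needs a framework which includes irrational theories. Moriwaki \cite{Mo1} gave one with the notion of a full vertex algebra. Its main axiom is the bootstrap equation: the three ways of composing two vertex operators are expansions of one single-valued function. He verified this axiom for lattice theories and found that it persists as the splitting into left and right movers ranges over a Grassmannian. In \cite{Mo2} he extended the construction to the current-current deformations studied in \cite{ChS,FR}. Unitarity of full vertex operator algebras was defined in \cite{AMT}.

In this paper we use this idea to answer the question affirmatively. The argument has three parts:
\begin{itemize}
\item we realize every discriminant form by a vertex operator algebra without currents, using only modules of large weight (Section \ref{sec_voa});
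\item we glue this algebra to a lattice, and obtain both the bootstrap equation and unitarity from one explicit four point function (Section \ref{sec_construction});
\item we determine the marginal fields and the duality group, and show that the quotient is a closed manifold (Section \ref{sec_manifold}).
\end{itemize}

\subsection{Main result}
By a \emph{conformal field theory} we mean a unitary full vertex operator algebra $F=\bigoplus F_{h,\h}$ with a unique vacuum, a discrete spectrum and a modular invariant partition function. Marginal fields are the elements of $F_{1,1}$, and \emph{relevant fields} are those of $F_{h,h}$ with $0<h<1$.

An even lattice $L_0$ is \emph{anisotropic} if $(\la,\la)\neq0$ for every non-zero $\la\in L_0$. Let $\Gr$ be the Grassmannian of orthogonal splittings $L_0\otimes\R=H_l\oplus H_r$ into a positive and a negative definite subspace.

\begin{mainthm}
Let $L_0$ be an anisotropic even lattice of signature $(n,m)$ with $n,m\geq1$. There are conformal field theories $F_p$, $p\in\Gr$, with $c=\bar c$, and a subgroup $G\subset O(L_0)$ of finite index, with the following properties.
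\begin{enumerate}
\item No $F_p$ has a relevant field. The marginal fields of $F_p$ are exactly the current bilinears $(H_l\otimes H_r)_\C$.
\item The family is the current-current deformation of each of its members. The tangent space $T_p\Gr$ is identified with the space of all real marginal fields of $F_p$, and the Zamolodchikov metric is the invariant metric of $\Gr$.
\item $F_p\cong F_{p'}$ if and only if $p'\in Gp$.
\item $G\backslash\Gr$ is a closed manifold of dimension $nm$ with universal cover $\Gr$.
\end{enumerate}
\end{mainthm}

By (1) and (2), no marginal deformation leaves the family at any point, so $G\backslash\Gr$ is the whole conformal manifold. It has finite diameter, and each non-trivial free homotopy class of loops contains a shortest one. Hence both conjectures of Ooguri and Vafa quoted above fail for two dimensional conformal manifolds. We know of no earlier example.

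Two limits of the statement should be noted. We use ``conformal manifold'' in its usual sense, through marginal fields, and do not put a topology on the class of all full vertex operator algebras. Also, we do not claim that our theories are string vacua or have weakly curved gravity duals, so the conjectures in their original gravitational setting are not affected.

\subsection{Idea of the construction}
The quotient $O(L_0)\backslash\Gr$ is compact when $L_0$ is anisotropic. However, the lattice theory of \cite{Mo1} is modular invariant only for a unimodular lattice, and an indefinite unimodular lattice is isotropic. So the discriminant form must be cancelled by a second factor. A lattice vertex algebra will not do, since its currents enlarge the Grassmannian and bring back the ends. We need a factor without currents. Its modules must also be so heavy that no further field becomes marginal anywhere on $\Gr$. Such factors are obtained from cyclic orbifolds of lattice vertex algebras by a coding argument.

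Several ingredients have predecessors. Gluing an indefinite lattice to a vertex operator algebra with group-like fusion is used in \cite{HS,Mo2}, and the orbifolds we need were studied by Lam \cite{La1}. In physical terms our theories are asymmetric orbifolds \cite{NSV,HMV}, for which arithmetic duality groups are familiar. The use of large lattices to remove all relevant fields, at one point of a non-compact moduli space, appears in \cite{PMN}.

\subsection{Outline}
Section \ref{sec_voa} constructs the factor without currents. Section \ref{sec_construction} builds the full vertex operator algebras and proves unitarity and modular invariance. Section \ref{sec_manifold} proves the Main Theorem, and Section \ref{sec_example} gives examples.

\section*{Preliminaries and Notations}

We follow \cite{Mo1}, except that $|z|$ is the usual absolute value. We write $\uz$ for the pair $(z,\z)$. A full vertex algebra is a graded space $F=\bigoplus_{h-\h\in\Z}F_{h,\h}$ with a vacuum $\1$ and a lower truncated vertex operator $Y(-,\uz)$, compatible with the grading and the vacuum, which satisfies the following \emph{bootstrap axiom}. For $a_1,a_2,a_3\in F$ and $u$ in the graded dual, the series
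\begin{equation}\label{eq_three}
\begin{gathered}
u(Y(a_1,\uz_1)Y(a_2,\uz_2)a_3),\qquad u(Y(a_2,\uz_2)Y(a_1,\uz_1)a_3),\\
u(Y(Y(a_1,\uz_0)a_2,\uz_2)a_3),\qquad z_0=z_1-z_2,
\end{gathered}
\end{equation}
are the expansions of one function $\mu(z_1,z_2)$, in the class $\mathrm{GCor}_2$ of \cite{Mo1}, in the domains $|z_1|>|z_2|$, $|z_2|>|z_1|$ and $|z_2|>|z_0|$. We only need that this class contains the linear combinations of
\begin{equation}\label{eq_class}
P\cdot|z_1|^{2r_{13}}|z_2|^{2r_{23}}|z_1-z_2|^{2r_{12}},\qquad r_{ij}\in\R,
\end{equation}
where $P$ is a Laurent polynomial in $z_1,z_2,z_1-z_2$ and their conjugates. The expansions of \eqref{eq_class} converge absolutely in the three domains.

A full vertex operator algebra has, in addition, a holomorphic and an anti-holomorphic conformal vector, with modes $L(k),\Ld(k)$ and central charges $c,\bar c$. Its spectrum is \emph{discrete} if $\bigoplus_{h+\h<E}F_{h,\h}$ is finite dimensional for all $E$. Suppose that $F$ is simple, $F_{0,0}=\C\1$ and $L(1)F_{1,0}=\Ld(1)F_{0,1}=0$. Then $F$ has a unique invariant bilinear form with $(\1,\1)=1$, and this form is symmetric and non-degenerate \cite[Section 3.1]{Mo1}. For quasi-primary $a,a'\in F_{h,\h}$ we have \cite[Sections 3.1 and 3.4]{Mo1}
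\begin{equation}\label{eq_invariance}
\begin{aligned}
(Y(a,\uz)v,v')&=(-1)^{h-\h}z^{-2h}\z^{-2\h}(v,Y(a,\uz^{-1})v'),\\
(\1,Y(a,\uz)a')&=(-1)^{h-\h}z^{-2h}\z^{-2\h}(a,a').
\end{aligned}
\end{equation}
We call $F$ \emph{unitary} if it has an anti-linear involutive automorphism $\phi$, fixing the conformal vectors, such that $\langle a,a'\rangle=(\phi a,a')$ is positive definite \cite{AMT}. The partition function is
\[
Z_F(\tau)=\mathrm{tr}_F\,e^{2\pi i\tau(L(0)-c/24)}e^{-2\pi i\bar\tau(\Ld(0)-\bar c/24)}.
\]
We write $\bar U$ for the anti-holomorphic copy of a vertex operator algebra $U$.

Let $H$ be a real quadratic space of signature $(n,m)$. We regard a point of its Grassmannian $\Gr$ as the projection $p$ onto $H_l$, and put $\p=1-p$. The form
\[
(\la,\la')_p=(p\la,p\la')-(\p\la,\p\la')
\]
is positive definite.

\section{Vertex operator algebras without currents}\label{sec_voa}

In this section we construct the factor which cancels the discriminant form. The result is Proposition \ref{realization}.

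\subsection{Metric groups and codes}
A \emph{metric group} is a finite abelian group $B$ with a quadratic form $q:B\to\Q/\Z$ whose polarization $\beta(x,y)=q(x+y)-q(x)-q(y)$ is non-degenerate. We write $B^-$ for $(B,-q)$. A subgroup $C$ is \emph{isotropic} if $q|_C=0$, and \emph{Lagrangian} if moreover $C=C^\perp$. We write $A\prec B$ if $A\cong C^\perp/C$ for an isotropic $C\subset B$. This relation is transitive and compatible with orthogonal sums.

For a non-degenerate even lattice $L$, let $D(L)$ be $L^*/L$ with the form $(\la,\la)/2$. If $L'\subset L$ has finite index, then $D(L)\prec D(L')$.

For $x\in B^k$ let $\wt(x)$ be the number of non-zero coordinates. The next lemma uses two standard devices, the tensor power of an uncertainty inequality and the shortening of a self-dual code.

\begin{lem}\label{code}
Let $B$ be a metric group and $d\geq1$.
\begin{enumerate}
\item $B^8$ has a Lagrangian subgroup.
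\item For some $k$ there is an isotropic $C\subset B^k$ such that $C^\perp/C\cong B^-$ and $\wt(y)\geq d$ for all non-zero $y\in C^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N$ be the exponent of $B$, so that $2Nq=0$. We choose integers $a_0,\dots,a_3$ with $\sum a_i^2\equiv-1 \pmod{2N}$ such that, for each prime $\ell\mid 2N$, at least two of them are prime to $\ell$. By the Chinese remainder theorem it suffices to do this in each $\Z_\ell$. For $\ell=2$ take $(\sqrt{-7},1,1,2)$. For odd $\ell$ take $(1,a_1,a_2,0)$ with $a_1^2+a_2^2=-2$; this equation is solvable modulo $\ell$, and Hensel's lemma applies.

Let $M_1$ be the $4\times4$ matrix of multiplication by the quaternion with coordinates $a_i$, and set $M_t=M_1^{\otimes t}$. Then $M_t^TM_t\equiv(-1)^t\pmod{2N}$. For odd $t$ it follows that $q(M_tx)=-q(x)$ on $B^{4^t}$. Hence the graph $E_t=\{(x,M_tx)\}$ is Lagrangian in $B^{2\cdot4^t}$. The case $t=1$ is (1).

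We claim that
\begin{equation}\label{eq_uncertainty}
\wt(x)\,\wt(M_tx)\geq2^t\qquad\text{for }x\neq0 .
\end{equation}
The map $M_1$ is injective. If the only non-zero coordinate of $x\in B^4$ is $b$, then $M_1x$ has coordinates $\pm a_ib$, at least two of which are non-zero. This proves the case $t=1$.

For $t>1$ view $x$ as a matrix, so that $M_t$ acts by applying $M_1$ to the rows and then $M_{t-1}$ to the columns. Let $r$ be the number of non-zero rows. One of them has weight at most $\wt(x)/r$, so after the first step there are at least $2r/\wt(x)$ non-zero columns. Each column has weight at most $r$. By induction, each non-zero column has weight at least $2^{t-1}/r$ after the second step. This proves \eqref{eq_uncertainty}.

By \eqref{eq_uncertainty}, for large odd $t$ all non-zero elements of $E=E_t$ have weight at least $d+1$. Write $E\subset B\oplus B^k$ and set $C=\{y\mid(0,y)\in E\}$. Since $E=E^\perp$, the group $C^\perp$ is the projection of $E$ to $B^k$. Since $E$ has no element of weight one, $E\to C^\perp$ is bijective and $E\to B$ is surjective. Thus $C^\perp/C\cong B$ as groups, and the form changes sign because $E$ is isotropic. Non-zero elements of $C^\perp$ have weight at least $d$.
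\end{proof}

\subsection{Lattice orbifolds}
We call a vertex operator algebra $W$ \emph{admissible} if it is strongly rational and unitary, $W_1=0$, and every irreducible $W$-module is a unitary simple current. Let $W^b$, $b\in B$, be the irreducible modules, with $W^0=W$, lowest weights $\rho(b)$ and characters $\chi_b$. By unitarity, $\rho(b)>0$ for $b\neq0$. We use the following results of \cite[Sections 3 and 4]{EMS}.
\begin{enumerate}
\item[W1)] Fusion and $q=\rho \bmod\Z$ make $B$ a metric group, the \emph{fusion group}. The contragredient of $W^b$ is $W^{-b}$.
\item[W2)] $\chi_b(-1/\tau)=|B|^{-1/2}\sum_{b'}e^{-2\pi i\beta(b,b')}\chi_{b'}(\tau)$.
\item[W3)] $\bigoplus_bW^b$ is an abelian intertwining algebra \cite{DL1}. Its abelian $3$-cocycle has trace $e^{2\pi iq}$, in the convention in which the lattice vertex operator of $\la$ has self-braiding $e^{\pi i(\la,\la)}$.
\item[W4)] If $\bigoplus_{b\in C}W^b$ is a simple vertex operator algebra extending $W$, then $C$ is isotropic and the fusion group of the extension is $C^\perp/C$.
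\end{enumerate}
A tensor product of admissible algebras is admissible. Its fusion group is the orthogonal sum, and $\rho$ is additive.

\begin{lem}\label{orbifold}
Let $K$ be a positive definite even lattice without vectors of norm $2$. Let $g$ be an isometry without non-zero fixed vectors such that $(1-g)K^*\subset K$, and let $\hat g$ be its standard lift to $V_K$. Then $V_K^{\hat g}$ is admissible, and its fusion group $B$ satisfies $D(K)\prec B$.
\end{lem}
\begin{proof}
The algebra $V_K^{\hat g}$ is strongly rational by \cite{Mi,CM}. Lam \cite{La1} proved that all its irreducible modules are simple currents when $g$ acts trivially on $K^*/K$. Each of them occurs in a $\hat g^j$-twisted $V_K$-module \cite{DRX}.

The lattice algebra and these twisted modules are unitary, and $\hat g$ is a unitary automorphism \cite{DLi,La2}. So $V_K^{\hat g}$ and its irreducible modules are unitary. (The statement about modules is also a special case of the recent general result \cite{OA}.) The weight one space of $V_K$ is $K\otimes\C$, which has no $\hat g$-fixed vector. Finally, apply (W4) to the extension $V_K\supset V_K^{\hat g}$.
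\end{proof}

We apply this lemma to two families of lattices. Let $\Lambda$ be an odd positive definite unimodular lattice of rank $17$ and minimum $2$, for instance $(A_{11}E_6)^+$. It lies in the genus of $\Z^{17}$ \cite[Chapters 15 and 16]{CS}. For $N\geq2$ set
\[
K=A_{N-1}\otimes\Lambda=\{(x_1,\dots,x_N)\in\Lambda^N\mid\textstyle\sum x_i=0\},
\]
and let $g$ be the cyclic shift. The lattice $K$ is even. Its minimum is at least $4$, since a non-zero vector has at least two non-zero coordinates. The shift has no fixed vector in $K$, and $(1-g)K^*=K$ because $(1-g)A_{N-1}^*=A_{N-1}$.

Over each $\Z_\ell$ the lattice $K$ is isometric to $A_{N-1}^{17}$. So $D(K)\cong D(A_{N-1})^{17}$, and Lemma \ref{code} (1) gives $D(A_{N-1})\prec D(K)$. Thus, we have:

\begin{lem}\label{type_A}
For each $N\geq2$ there is an admissible algebra whose fusion group $B$ satisfies $D(A_{N-1})\prec B$.
\end{lem}

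Next let $K$ be the sum of $k$ copies of the Leech lattice, and let $g$ act diagonally by an isometry of order $3$ without fixed vectors \cite[Chapter 10]{CS}. The two twisted modules have lowest weight $4k/3$ \cite{DL2}. This lies in $\frac13\Z$, so the fusion group is a hyperbolic plane over $\Z/3$ \cite[Section 5]{EMS}. The two non-trivial eigenspaces of $\hat g$ in $V_K$ have lowest weight $1$. Thus, we have:

\begin{lem}\label{marker}
For each $k\geq1$ there is an admissible algebra $T_k$ of central charge $24k$ with fusion group $\{ie+jf\mid i,j\in\Z/3\}$ and $q(ie+jf)=ij/3$. It satisfies $\rho(\pm e)=1$, and $\rho(ie+jf)\geq4k/3$ for $j\neq0$.
\end{lem}

\subsection{Realization of discriminant forms}
Let $A$ be a metric group. A \emph{realization} of $A$ consists of an admissible $W$ with fusion group $B$, an isotropic $C\subset B$ and an isometry $\iota:A^-\to C^\perp/C$, such that
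\begin{equation}\label{eq_heavy}
\rho(b)>1\qquad\text{for all non-zero }b\in C^\perp .
\end{equation}
Its \emph{weight function} is $w(\xi)=\min\{\rho(b)\mid b\in\iota(\xi)\}$ for $\xi\in A$.

\begin{prop}\label{realization}
Let $L$ be a non-degenerate even lattice and $A=D(L)$. Then $A$ has a realization, of arbitrarily large central charge, such that $w(\xi)=w(\xi')$ only if $\xi$ and $\xi'$ generate the same subgroup of $A/3A$.
\end{prop}

Condition \eqref{eq_heavy} will exclude unwanted marginal fields. The property of $w$ will exclude torsion from the duality group. It is obtained from the following lemma, where $[\,\cdot\,]$ is $1$ or $0$ according as the enclosed statement is true or false.

\begin{lem}\label{marking}
Suppose $A$ has a realization with weight function $w$, and let $\psi:A\to\Z/3$ be a homomorphism. Then $A$ has a realization with weight function $w(\xi)+[\psi(\xi)\neq0]$, whose central charge is larger by at least $24$.
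\end{lem}
\begin{proof}
Take $k$ with $4k/3>1+\max w$ and consider $W\otimes T_k$. Identify $A$ with $C^\perp/C$ by $\iota$, and let $q,\beta$ be the forms of the latter. By non-degeneracy there is $\alpha$ with $\beta(\alpha,\xi)=\psi(\xi)/3$ for all $\xi$. Then $3\alpha=0$, so $3q(\alpha)=0$.

Choose $i\in\Z/3$ with $q(\alpha)+i/3=0$. The element $u=\alpha+ie+f$ of $(C^\perp/C)\oplus\langle e,f\rangle$ is isotropic of order $3$. The map $\xi\mapsto\xi-\psi(\xi)e$ preserves $q$ and takes values in $u^\perp$. It is injective modulo $\langle u\rangle$, so by counting it is an isometry onto $u^\perp/\langle u\rangle$.

Let $C'\subset C^\perp\oplus\langle e,f\rangle$ be the preimage of $\langle u\rangle$. The coset of $C'$ corresponding to $\xi$ consists of the elements $b-\psi(\xi)e$ with $b\in\iota(\xi)$, together with elements having a non-zero $f$-component. The former have weight $\rho(b)+[\psi(\xi)\neq0]$, and they vanish if $b=0$. The latter have weight at least $4k/3$. This gives both \eqref{eq_heavy} and the stated weight function.
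\end{proof}

\begin{proof}[proof of Proposition \ref{realization}]
Let $\mathcal S$ be the class of metric groups $X$ such that $X\prec B$ for the fusion group $B$ of some admissible algebra. It is closed under orthogonal sums and under $\prec$. By Lemma \ref{code} (2) it is closed under $X\mapsto X^-$.

Let $M>0$ be even. By Lemma \ref{type_A}, $\mathcal S$ contains $D(A_{4M-1})$, which is $\Z/4M$ with $q(x)=(4M-1)x^2/8M$. The subgroup $\{0,2M\}$ is isotropic, and its annihilator consists of the elements $2y$. Since $q(2y)=-y^2/2M$, the subquotient is the discriminant form of the rank one lattice $\langle-M\rangle$. Hence $D(\langle\pm M\rangle)\in\mathcal S$. The lattice $L$ contains an orthogonal sum of such lattices with finite index, so $A\in\mathcal S$.

Choose an admissible $W'$ with fusion group $B'$ and an isotropic $I\subset B'$ with $I^\perp/I\cong A$. Choose $d$ such that $d\rho(b)>1$ for all non-zero $b\in B'$. Lemma \ref{code} gives $C'\subset(B')^k$ with $C'^\perp/C'\cong(B')^-$. Let $C\subset C'^\perp$ be the preimage of $I$. Then $C^\perp/C\cong A^-$ and $C^\perp\subset C'^\perp$. So $W=(W')^{\otimes k}$ and $C$ give a realization. Let $w_0$ be its weight function.

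Let $\psi_1,\dots,\psi_s$ be all homomorphisms $A\to\Z/3$, and let $R>\max w_0$ be an integer. Repeated use of Lemma \ref{marking} gives a realization with
\[
w(\xi)=w_0(\xi)+R\sum_{j=1}^s2^j[\psi_j(\xi)\neq0].
\]
The integer part of $w(\xi)/R$ determines which $\psi_j$ vanish on $\xi$, hence the subgroup of $A/3A$ generated by $\xi$. Further use of the lemma with $\psi=0$ increases the central charge and does not change $w$.
\end{proof}

\section{Construction}\label{sec_construction}

In this section we extend the lattice construction of \cite[Section 5]{Mo1}, replacing the twisted group algebra by the modules of an admissible algebra $W$.

Let $H$ be a real quadratic space of signature $(n,m)$, possibly zero, and let $B$ be the fusion group of $W$. Let $\Gamma\subset H\times B$ be a discrete cocompact subgroup. We write $x=(\la_x,b_x)$ for its elements and set $W^x=W^{b_x}$. We assume that $\Gamma$ is \emph{even and self-dual}, that is:
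\begin{enumerate}
\item[E1)] $(\la_x,\la_x)/2+q(b_x)=0$ in $\R/\Z$ for all $x\in\Gamma$;
\item[E2)] $\Gamma$ equals its annihilator under the pairing $(\la,\la')+\beta(b,b')\in\R/\Z$.
\end{enumerate}

\subsection{Four point functions}
For $x_1,x_2,x_3\in\Gamma$ put $s_{ij}=(\la_{x_i},\la_{x_j})$ and
\begin{gather*}
J_1=z_1^{s_{13}}z_2^{s_{23}}(z_1-z_2)^{s_{12}},\qquad
J_2=z_1^{s_{13}}z_2^{s_{23}}(z_2-z_1)^{s_{12}},\\
J_3=(z_2+z_0)^{s_{13}}z_2^{s_{23}}z_0^{s_{12}}.
\end{gather*}
Each binomial is expanded in non-negative powers of its second term. The next lemma is the usual construction of a simple current extension \cite{DL1,EMS}.

\begin{lem}\label{intertwiner}
There are non-zero intertwining operators $\Y=\Y_{x,y}$ of type $\binom{W^{x+y}}{W^x\;W^y}$ for $x,y\in\Gamma$, which are the canonical ones when $x$ or $y$ is $0$, with the following property. For $w_i\in W^{x_i}$ and $w'$ in the contragredient of $W^{x_1+x_2+x_3}$, the series
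\begin{gather*}
J_1\cdot w'(\Y(w_1,z_1)\Y(w_2,z_2)w_3),\qquad
J_2\cdot w'(\Y(w_2,z_2)\Y(w_1,z_1)w_3),\\
J_3\cdot w'(\Y(\Y(w_1,z_0)w_2,z_2)w_3)
\end{gather*}
are the expansions of one element of $\C[z_1^{\pm1},z_2^{\pm1},(z_1-z_2)^{-1}]$.

Any other such family is $\kappa(x,y)\Y_{x,y}$ with $\kappa(x,y)=r(x)r(y)/r(x+y)$ for a function $r:\Gamma\to\C^\times$ with $r(0)=1$. If $\kappa$ is positive, $r$ can be taken positive.
\end{lem}
\begin{proof}
Start with the operators of (W3). By (E1), the factors $J_i$ remove all fractional powers. The generalized Jacobi identity then gives the required property up to scalars depending only on $x_1,x_2,x_3$.

These scalars form a normalized abelian $3$-cocycle on $\Gamma$. It is the product of the pull-back of the cocycle in (W3) and the cocycle of the factors $J_i$, which has trivial associator and braiding $e^{\pi i(\la_x,\la_y)}$. Its trace is $e^{2\pi iq(b_x)+\pi i(\la_x,\la_x)}=1$. By the theorem of Eilenberg and Mac Lane \cite[Section 3]{JS}, an abelian $3$-cocycle with trivial trace is a coboundary. So rescaling the operators removes the scalars.

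The fusion rules equal one, so a second family differs from the first by scalars $\kappa(x,y)$, with $\kappa(x,0)=\kappa(0,x)=1$. The three series are not identically zero, and comparing them gives
\begin{align*}
\kappa(x_1,x_2+x_3)\kappa(x_2,x_3)&=\kappa(x_2,x_1+x_3)\kappa(x_1,x_3)\\
&=\kappa(x_1+x_2,x_3)\kappa(x_1,x_2).
\end{align*}
Hence $\kappa$ is a symmetric $2$-cocycle. It is a coboundary because $\C^\times$ and $\R_{>0}$ are divisible.
\end{proof}

Fix $p\in\Gr$. Let $M_p(\la)$ be the Fock module of the Heisenberg algebra of $(H,(-,-)_p)$, generated by a vector $e^\la$ with $h(0)e^\la=(h,\la)_pe^\la$. The currents of $H_l$ are holomorphic and those of $H_r$ are anti-holomorphic. The weights of $e^\la$ are $(p\la,p\la)/2$ and $-(\p\la,\p\la)/2$.

Let $I_p(-,\uz)$ be the free field operator of \cite[Section 5.1]{Mo1} without its cocycle. On $M_p(\la')$ it is
\[
I_p(e^\la,\uz)=E^-(\la,\uz)E^+(\la,\uz)\,e_\la\,z^{(p\la,p\la')}\z^{-(\p\la,\p\la')},
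\]
where $E^\pm$ are the exponentials of the annihilation and creation modes and $e_\la e^{\la'}=e^{\la+\la'}$. It is extended to descendants by normally ordered products. Set
\[
F_p(\Gamma)=\bigoplus_{x\in\Gamma}F^x,\qquad F^x=M_p(\la_x)\otimes W^x,
\]
and define $Y(u\otimes w,\uz)=I_p(u,\uz)\otimes\Y(w,z)$.

\begin{prop}\label{full}
$F_p(\Gamma)$ is a full vertex operator algebra with discrete spectrum and central charges $(n+c_W,m)$.
\end{prop}
\begin{proof}
The weights occurring in $F^x$ are
\begin{equation}\label{eq_weights}
h=\tfrac12(p\la_x,p\la_x)+\rho(b_x)+i,\qquad \h=-\tfrac12(\p\la_x,\p\la_x)+j,
\end{equation}
with integers $i,j\geq0$. By (E1), $h-\h\in\Z$. The spectrum is discrete because $\Gamma$ is discrete and $(-,-)_p$ is positive definite. The truncation, grading and vacuum axioms follow from those of the two tensor factors. The conformal vectors are those of $F^0$.

It remains to check the bootstrap axiom. Put $r_{ij}=-(\p\la_{x_i},\p\la_{x_j})$, so that $(p\la_{x_i},p\la_{x_j})=s_{ij}+r_{ij}$. Form the three series \eqref{eq_three} with $I_p$ in place of $Y$ and with vectors in $M_p(\la_{x_i})$. By Wick's theorem they are $J_1$, $J_2$ and $J_3$ times the expansions of one function of the form \eqref{eq_class}.

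Now multiply by the corresponding series for $\Y$. By Lemma \ref{intertwiner}, the factors $J_i$ combine with these series to give the expansions of one rational function. So the three series for $Y$ are the expansions of one function, again of the form \eqref{eq_class}.
\end{proof}

\subsection{Unitarity}
The relative signs of the Hermitian forms on the spaces $F^x$ are fixed by comparing two channels of a four point function. A similar comparison underlies the positivity results of Gui \cite{Gu}.

\begin{prop}\label{unitary}
$F=F_p(\Gamma)$ is unitary, and $F_{0,0}=\C\1$.
\end{prop}
\begin{proof}
The subalgebra $F^0$ is unitary, and the $F^x$ are pairwise non-isomorphic irreducible unitary $F^0$-modules. As $\Y_{x,-x}\neq0$, any non-zero ideal contains $F^0$, so $F$ is simple. By \eqref{eq_weights}, $F_{0,0}=\C\1$. The operators $L(1),\Ld(1)$ preserve each $F^x$, so $L(1)F_{1,0}=\Ld(1)F_{0,1}=0$ follows from the same statement for $F^0$. Thus $F$ has a normalized invariant bilinear form. It pairs $F^x$ with $F^{-x}$.

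Let $\theta$ be the anti-linear involution of $W$. Since $W^b$ is unitary, there is an anti-linear bijection $W^b\to W^{-b}$ which intertwines the actions of $W$ through $\theta$. On the Fock modules, the anti-linear map
\[
h_1(-k_1)\cdots h_j(-k_j)e^\la\longmapsto(-1)^jh_1(-k_1)\cdots h_j(-k_j)e^{-\la}\qquad(h_i\in H)
\]
commutes with $I_p$. Let $\phi:F^x\to F^{-x}$ be the tensor product of these maps. For $x=0$ we take the involution of $F^0$.

The sesquilinear form $\langle a,a'\rangle=(\phi a,a')$ on $F^x$ is non-zero and $F^0$-invariant. By Schur's lemma it is a multiple of a positive definite form. We rescale $\phi$ on each $F^x$ so that $\langle-,-\rangle$ is positive definite.

Transporting $\Y$ by $\phi$ gives a second family as in Lemma \ref{intertwiner}. Hence
\[
Y(\phi a,\uz)\phi v=\kappa(x,y)\,\phi(Y(a,\uz)v)\qquad(a\in F^x,\ v\in F^y),
\]
where $\phi$ acts on the coefficients and $\kappa$ is a symmetric $2$-cocycle. We claim that $\kappa(x,y)>0$.

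Let $a$ and $v$ be non-zero lowest weight vectors. Let $(h,\h)$ be the weights of $a$, and put $\Delta=h+\h$ and $\epsilon=(-1)^{h-\h}$. Let $\mu(z_1,z_2)$ be the function which expands to $(\phi v,Y(\phi a,\uz_1)Y(a,\uz_2)v)$. For $0<t<1$, let $N(t)\geq0$ be the sum of the squared norms of the homogeneous components of $Y(a,t)v$. By \eqref{eq_invariance},
\[
N(t)=\kappa(x,y)^{-1}\bigl(Y(\phi a,t)\phi v,Y(a,t)v\bigr)=\kappa(x,y)^{-1}\epsilon\,t^{-2\Delta}\mu(t^{-1},t).
\]
For $t$ near $1$, the same function is given by the third series in \eqref{eq_three}:
\[
\mu(t^{-1},t)=\bigl(\phi v,Y(Y(\phi a,z_0)a,t)v\bigr),\qquad z_0=t^{-1}-t.
\]
The series $Y(\phi a,z_0)a$ lies in $F^0$. By \eqref{eq_invariance}, its vacuum component is $\epsilon\langle a,a\rangle z_0^{-2\Delta}\1$, and all its other components have higher order in $z_0$. Therefore
\[
\lim_{t\to1}(1-t^2)^{2\Delta}N(t)=\kappa(x,y)^{-1}\langle a,a\rangle\langle v,v\rangle ,
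\]
which proves the claim.

By Lemma \ref{intertwiner}, we can rescale $\phi$ by positive numbers so that $\kappa=1$. Then $\phi$ is an anti-linear automorphism, and $\langle-,-\rangle$ is still positive definite. Uniqueness of the invariant form gives $(\phi a,\phi a')=\overline{(a,a')}$. Hence
\[
(\phi^2a,\phi a')=\overline{\langle a,a'\rangle}=\langle a',a\rangle=(a,\phi a'),
\]
and so $\phi^2=1$.
\end{proof}

\subsection{Modular invariance}
The partition function of $F_p(\Gamma)$ is $Z(\tau)=\sum_{x\in\Gamma}f_\tau(x)$, where
\[
f_\tau(\la,b)=\frac{e^{\pi i\tau(p\la,p\la)+\pi i\bar\tau(\p\la,\p\la)}}{\eta(\tau)^n\,\overline{\eta(\tau)}^{\,m}}\,\chi_b(\tau).
\]
The pairing in (E2) identifies $H\times B$ with its Pontryagin dual. By the Gaussian integral, the formula $\eta(-1/\tau)=(-i\tau)^{1/2}\eta(\tau)$ and (W2), the Fourier transform of $f_\tau$ for the self-dual measure is $f_{-1/\tau}$. By (E2), $\Gamma$ has covolume one, and Poisson summation gives $Z(-1/\tau)=Z(\tau)$.

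Since $h-\h\in\Z$, the translation $\tau\mapsto\tau+1$ multiplies $Z$ by $e^{-2\pi i(c-\bar c)/24}$. The composite of the two transformations has order three, so this phase is a cube root of unity. Thus, we have:

\begin{prop}\label{modular}
For $F_p(\Gamma)$ we have $c-\bar c\in8\Z$, and
\[
Z(-1/\tau)=Z(\tau),\qquad Z(\tau+1)=e^{-2\pi i(c-\bar c)/24}Z(\tau).
\]
\end{prop}

The case $H=0$ supplies the factor which will balance the central charges. Let $K$ be an even unimodular lattice of rank $24$ or $32$ without vectors of norm $2$, such as the Leech or the Barnes--Wall lattice. Apply Lemma \ref{orbifold} with $g=-1$. The fusion group is $(\Z/2)^2$, and one of the two twisted classes $b$ has $\rho(b)=2$. The subgroup $\Gamma=\{0,b\}$ is even and self-dual. The resulting algebras are the $\Z/2$-orbifolds of \cite{FLM,DGM}, and they have no vectors of weight one. Every multiple of $8$ from $48$ on is a sum of $24$'s and $32$'s, so tensor products give:

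\begin{lem}\label{balance}
For each $c\in8\Z$ with $c\geq48$ there is a unitary vertex operator algebra $U$ of central charge $c$ with $U_0=\C\1$ and $U_1=0$, whose character is invariant under $\tau\mapsto-1/\tau$.
\end{lem}

\section{Conformal manifold}\label{sec_manifold}

In this section we prove the Main Theorem. Let $L$ be the lattice $L_0$ with its form multiplied by $3$. This changes neither the orthogonal group nor the Grassmannian. We have $L\subset3L^*$, and $|(\la,\la)|\geq6$ for all non-zero $\la\in L$. Set $H=L\otimes\R$ and $A=D(L)$.

Take a realization $(W,C,\iota)$ of $A$ as in Proposition \ref{realization}, with $c_W\geq50+m$. Define
\[
\Gamma=\{(\la,b)\in L^*\times C^\perp\mid b\in\iota(\la+L)\}.
\]
This group contains $L\times0$ with finite index. It satisfies (E1) because $\iota$ reverses the sign of the form. An element orthogonal to $L\times C$ lies in $L^*\times C^\perp$, and the graph of $\iota$ is Lagrangian in $A\oplus C^\perp/C$. This gives (E2).

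By Proposition \ref{modular} and Lemma \ref{balance} there is an algebra $U$ as in that lemma of central charge $c_W+n-m$. Set
\[
F_p=F_p(\Gamma)\otimes\bar U .
\]
By Propositions \ref{full}--\ref{modular} and \cite[Section 2.3]{Mo1}, $F_p$ is a conformal field theory with $c=\bar c=c_W+n$.

\subsection{Marginal fields}
Let $x\in\Gamma$ be non-zero. If $b_x\neq0$, then $h>1$ on $F^x$ by \eqref{eq_heavy} and \eqref{eq_weights}. If $b_x=0$, then $\la_x$ is a non-zero vector of $L$. In that case \eqref{eq_weights} gives $h\geq(\la_x,\la_x)/2$ and $\h\geq-(\la_x,\la_x)/2$, so $\max(h,\h)\geq3$. Neither bound depends on $p$.

So every state with $h,\h\leq1$ lies in $M_p(0)\otimes W\otimes\bar U$, and $W_1=U_1=0$. Thus, we have:

\begin{lem}\label{light}
For every $p$, the only non-zero spaces $(F_p)_{h,\h}$ with $h,\h\leq1$ are
\begin{gather*}
(F_p)_{0,0}=\C\1,\qquad (F_p)_{1,0}=(H_l)_\C,\qquad (F_p)_{0,1}=(H_r)_\C,\\
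(F_p)_{1,1}=(H_l\otimes H_r)_\C .
\end{gather*}
\end{lem}

Collecting the summands by their charge, we can write
\begin{equation}\label{eq_omega}
F_p=\bigoplus_{\la\in L^*}M_p(\la)\otimes\Omega^\la,\qquad
\Omega^\la=\bigoplus_{b\in\iota(\la+L)}W^b\otimes\bar U,
\end{equation}
and $Y=I_p\otimes\Y_\Omega$. The spaces $\Omega^\la$ and the operator $\Y_\Omega$ do not depend on $p$. Keeping these data fixed while $p$ varies is the current-current deformation of \cite{Mo2}. We now make the identification of tangent vectors explicit.

Let $e_i$ and $\bar e_j$ be bases of $H_l$ and $H_r$ which are orthonormal for $(-,-)_p$. For a real matrix $v=(v_{ij})$, define a marginal field $\mathcal O_v$ and an element $X_v\in\mathfrak{so}(H)$ by
\begin{gather*}
\mathcal O_v=\sum v_{ij}\,e_i(-1)\bar e_j(-1)\1,\\
X_ve_i=\sum_jv_{ij}\bar e_j,\qquad X_v\bar e_j=\sum_iv_{ij}e_i .
\end{gather*}
By Lemma \ref{light}, the $\mathcal O_v$ are all the real marginal fields. The curves $p_t=e^{tX_v}pe^{-tX_v}$ are all the geodesics of $\Gr$ through $p$, and $p_t$ is the deformation generated by $\mathcal O_v$. Indeed, on $e^\la\otimes\Omega^\la$ we find from \eqref{eq_weights} that
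\[
\frac{dh}{dt}\Big|_{t=0}=\frac{d\h}{dt}\Big|_{t=0}=-\sum v_{ij}(\la,e_i)_p(\la,\bar e_j)_p .
\]
The sum on the right is the three point coupling of these states to $\mathcal O_v$, as first order conformal perturbation theory requires. Moreover,
\[
\langle\mathcal O_v,\mathcal O_v\rangle=\sum v_{ij}^2=\tfrac12\mathrm{tr}\,X_v^2 .
\]
Thus, we have:

\begin{prop}\label{tangent}
The map $X_v\mapsto\mathcal O_v$ is an isometry from $T_p\Gr$, with its invariant metric, onto the space of all real marginal fields of $F_p$.
\end{prop}

\subsection{Duality group}
Let $G$ be the set of $\gamma\in O(L)$ for which there is a linear bijection $f$ of $\bigoplus_\la\Omega^\la$ such that $f(\Omega^\la)=\Omega^{\gamma\la}$, and $f$ preserves $\Y_\Omega$, the vacuum and the conformal vectors of $W$ and $\bar U$. This is a group. It is the duality group in the sense of \cite{Mo2}.

\begin{prop}\label{duality}
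\begin{enumerate}
\item $F_p\cong F_{p'}$ if and only if $p'=\gamma p\gamma^{-1}$ for some $\gamma\in G$.
\item $G$ has finite index in $O(L)$.
\item If $\gamma\in G$ has a fixed point in $\Gr$, then $\gamma=\pm1$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) An isometry $\gamma$ with $p'=\gamma p\gamma^{-1}$ induces maps $\gamma_*:M_p(\la)\to M_{p'}(\gamma\la)$ which carry $I_p$ to $I_{p'}$. For $\gamma\in G$, the map $\gamma_*\otimes f$ is therefore an isomorphism.

Conversely, let $\Phi:F_p\to F_{p'}$ be an isomorphism. By Lemma \ref{light}, its restriction to weights $(1,0)$ and $(0,1)$ is a linear map $\gamma$ of $H_\C$ with $p'\gamma=\gamma p$. It preserves the operator products of the currents, so it is an isometry. We have $\Phi h(k)=(\gamma h)(k)\Phi$, so $\Phi$ sends charge $\la$ to charge $\gamma\la$. The set of charges is $L^*$ on both sides. Hence $\gamma$ is real and lies in $O(L^*)=O(L)$.

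It follows that $\Phi=\gamma_*\otimes f$ with $f(\Omega^\la)=\Omega^{\gamma\la}$. Apply $\Phi$ to $Y(e^\la\otimes w,\uz)(e^{\la'}\otimes w')$ and take the component along $e^{\gamma(\la+\la')}$. This shows that $f$ preserves $\Y_\Omega$. Both $\Phi$ and $\gamma_*$ preserve the vacuum and the conformal vectors, so $f$ does too. Thus $\gamma\in G$.

(2) Suppose that $\gamma\in O(L)$ acts trivially on $A$. Then it acts on $\Gamma$ by $(\la,b)\mapsto(\gamma\la,b)$, and $W^{\gamma x}=W^x$. The operators $\Y_{\gamma x,\gamma y}$ form a second family as in Lemma \ref{intertwiner}. So they equal $r(x)r(y)r(x+y)^{-1}\Y_{x,y}$ for some $r$. The maps $r(x)^{-1}\mathrm{id}:W^x\to W^{\gamma x}$, tensored with the identity of $\bar U$, show that $\gamma\in G$. Since $A$ is finite, (2) follows.

(3) The lowest weight of $\Omega^\la$ for the conformal vector of $W$ is $w(\la+L)$. So every $\gamma\in G$ preserves $w$. By Proposition \ref{realization}, $\gamma$ preserves every line in $A/3A=L^*/3L^*$. It therefore acts on this vector space as a scalar, and one of $\pm\gamma$ is congruent to $1$ modulo $3$.

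If $\gamma$ fixes $p$, then $\pm\gamma$ preserve the lattice $L^*$ and the positive definite form $(-,-)_p$, so they have finite order. By Minkowski's lemma, an integer matrix of finite order which is congruent to $1$ modulo $3$ is the identity. Hence $\gamma=\pm1$.
\end{proof}

\subsection{Compactness}
The last step is the classical compactness criterion for orthogonal groups. We include the short proof.

\begin{lem}\label{compact}
$O(L)\backslash\Gr$ is compact.
\end{lem}
\begin{proof}
For every $p$, the form $(-,-)_p$ has determinant $|\det L|$ on $L$, and $(\la,\la)_p\geq|(\la,\la)|\geq6$ for non-zero $\la\in L$. By Hermite's reduction theory there is a constant $R$, independent of $p$, such that $L$ has a basis $(\la_i)$ with $(\la_i,\la_i)_p\leq R$ for all $i$.

Then $|(\la_i,\la_j)|\leq R$, so only finitely many integral Gram matrices occur. Two bases with the same Gram matrix differ by an element of $O(L)$. For a fixed basis, the set of $p$ with $(\la_i,\la_i)_p\leq R$ for all $i$ is compact. So finitely many compact sets meet all orbits.
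\end{proof}

\begin{proof}[proof of the Main Theorem]
Assertion (1) is Lemma \ref{light}, and (2) follows from \eqref{eq_omega} and Proposition \ref{tangent}. Assertion (3) and the finiteness of the index are in Proposition \ref{duality}.

The group $G$ is discrete, so it acts properly on $\Gr$. The elements $\pm1$ act trivially, and by Proposition \ref{duality} (3) no other element has a fixed point. The quotient is compact by Lemma \ref{compact} and Proposition \ref{duality} (2). Since $\Gr$ is a contractible manifold of dimension $nm$, we obtain (4).
\end{proof}

\section{Example}\label{sec_example}

Let $L_0$ be $\Z^{n+m}$ with $(\la,\la)=2Q(\la)$, where $Q$ is one of the following forms. Each is anisotropic, as one sees by descent at the prime $2$ or $3$.
\[
\begin{array}{c|c|l}
Q&(n,m)&\text{conformal manifold}\\ \hline
x^2-2y^2&(1,1)&\text{a circle}\\
x^2+y^2-3z^2&(2,1)&\text{a closed hyperbolic surface}\\
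x^2+y^2+z^2-7u^2&(3,1)&\text{a closed hyperbolic three-manifold}\\
x^2+y^2-3z^2-3u^2&(2,2)&\text{a compact quotient of }\mathbb H^2\times\mathbb H^2
\end{array}
\]

In the first case $\Gr$ is a line, parametrized by the rapidity $t$ of a boost. Multiplication by the unit $3+2\sqrt2$ translates it by $\log(3+2\sqrt2)$, and the circumference of the conformal manifold is an integer multiple of this number. The theory has one real marginal field up to scale, and following it leads back to the starting point. The energy of each state of non-zero charge tends to infinity as $t\to\pm\infty$. Nevertheless the spectrum as a whole is periodic, because the unit permutes the charges.

In all cases the smallest non-zero value of $h+\h$ equals $1$ on the entire conformal manifold, so the gap never closes.

\begin{rem}
By Meyer's theorem \cite[Chapter IV]{Se}, an indefinite lattice of rank at least five is isotropic. So the four signatures above, and their mirror images, are the only ones to which the Main Theorem applies. In these signatures it realizes every commensurability class of compact quotients $O(L_0)\backslash\Gr$. We have not decided whether compact conformal manifolds of dimension greater than four exist. The central charges in our construction are very large, and we have not tried to minimize them.
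\end{rem}

\end{document}
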